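# TYPE III FACTORS WITHOUT OUTER AUTOMORPHISMS

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a σ-finite factor of type III all of whose automorphisms are inner. More generally, given a σ-finite von Neumann algebra $Q$ and an arbitrary group $G$, we find a σ-finite type III$_0$ factor $M$ that contains $Q$ with expectation and satisfies $\operatorname{Out}(M)\simeq G$. Modular theory rules out such statements for factors with separable predual. Our example with trivial outer automorphism group has predual of density character $2^{\aleph_0}$, and we show that under Martin's axiom there is no smaller one.

**Content**

0. Introduction
1. Rigidity theorems and periodic states
2. Construction of the amalgam
3. Controlling intertwiners
4. Rigid subalgebras: leaves are sent to leaves
5. Automorphisms commuting with the scaling
6. Passing to fixed points: factors with prescribed $\operatorname{Out}(M)$

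Appendix: An ergodic automorphism with trivial 1-cohomology

## 0. Introduction.

Must a factor of type III have an outer automorphism? If its predual is separable, the modular group provides one. We show that in general the answer is negative, already for σ-finite factors, i.e. factors with a faithful normal state. As usual, $\operatorname{Out}(M)=\operatorname{Aut}(M)/\operatorname{Int}(M)$.

**0.1. Theorem.** *There exists a σ-finite factor $M$ of type* III *with $\operatorname{Out}(M)=\{1\}$. Its predual has density character $2^{\aleph_0}$.*

No axioms beyond ZFC are used. In fact, once separability is dropped, there is no restriction at all on the outer automorphism group of a type III factor, even if one prescribes a subalgebra with expectation:

**0.2. Theorem.** *Let $Q$ be a σ-finite von Neumann algebra and $G$ any group. There exist a σ-finite factor $M$ of type* III$_0$ *and an action $\Theta$ of $G$ on $M$ such that:*

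*1°. $M$ contains $Q$ as the range of a faithful normal conditional expectation.*

*2°. Each automorphism of $M$ has the form $\operatorname{Ad}(u)\circ\Theta_g$, with $u\in\mathcal U(M)$ and a unique $g\in G$. Thus $\operatorname{Out}(M)\simeq G$.*

*3°. The density character of $M_*$ is at most $\mathfrak m=\max(2^{\aleph_0},|G|,\operatorname{dens}Q_*)$.*

The size in 0.1 cannot be lowered in ZFC. Let $\operatorname{cov}(\mathcal M)$ be the least number of meagre sets covering $\mathbb R$. It equals $2^{\aleph_0}$ under Martin's axiom.

**0.3. Proposition.** *If all modular automorphisms of a σ-finite type* III *factor $M$ are inner, then $\operatorname{dens}M_*\geq\operatorname{cov}(\mathcal M)$.*

The proof of 0.2 occupies Sections 2 to 6. The factor $M$ is the fixed point algebra of a trace scaling automorphism $\theta$ of a type II$_\infty$ algebra $N$. We build $N$ as a star shaped amalgam, attaching to a central algebra $V$ many "leaves" $P\overline\otimes A$. Here $P$ is an amplified property (T) factor without outer automorphisms and $A$ is abelian. Each gluing map is twisted by a random outer automorphism, which serves as a label of the leaf.

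By a theorem of Ioana, Peterson and Popa on rigid subalgebras of amalgams, an automorphism of $N$ must locally send leaves to leaves. It must then respect the labels, which are chosen so that only $G$ and the powers of $\theta$ survive. The remaining outer automorphisms of $M$ come from 1-cocycles for the action of $\theta$ on the center of $N$. We choose that center so large that all of them are coboundaries.

Whether every II$_1$ factor has an outer automorphism was asked by Connes in 1973 and studied by Sakai ([S]). Ioana, Peterson and Popa gave the negative answer ([IPP]), and explicit examples followed in ([PV1]). Vaes showed that every second countable locally compact group is the outer automorphism group of a II$_1$ factor ([V]).

A type III factor with separable predual has outer modular automorphisms, by Kallman's theorem ([K]). Within that class, Chakraborty constructed a III$_1$ factor with $\operatorname{Out}(M)\simeq\mathbb R$ ([Ch]). Novac and Vaes realized, on full III$_1$ factors, all second countable locally compact groups with a central copy of $\mathbb R$ ([NV]).

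Without separability, Connes had observed that the modular automorphisms of a type III factor can all be inner ([C1], §1.5). This leaves the extended modular automorphisms of ([CT]), and all the non-modular ones. As far as we know, it had remained open whether these can be eliminated too.

Several devices used below have precedents. Amalgams over the hyperfinite factor are used to control automorphisms in ([IPP]), and amalgams of two property (T) factors over it appear in ([FIT]). Cocycle superrigidity enters the computations of ([PV1], [Ch], [NV]). Our coding of $G$ is a form of the classical Cayley graph argument (cf. [dG]).

## 1. Rigidity theorems and periodic states.

We write $\otimes$ for the von Neumann tensor product and $R$ for the hyperfinite II$_1$ factor. An algebra is called *separable* if its predual is. For subalgebras $L\subset rXr$ and $Y\subset X$ of a tracial algebra $X$, we write $L\prec Y$ if there exist a projection $q\in L$, a normal $*$-homomorphism $\pi:qLq\to Y$ and a non-zero partial isometry $w\in qX\pi(q)$ with $aw=w\pi(a)$ for all $a\in qLq$ ([P2]).

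**1.1. Results from the literature.** We use the following.

**(a)** ([CIOS], §2.2) There is a property (T) II$_1$ factor $P_0$ with trivial outer automorphism group and trivial fundamental group. Hence all automorphisms of $P=P_0\otimes\mathcal B(\ell^2)$ are inner.

**(b)** ([P4]) Every separable II$_1$ factor $P_0$ contains a copy of $R$ such that the $R$-bimodule $L^2(P_0)\ominus L^2(R)$ is a multiple of the coarse bimodule $L^2(R)\otimes L^2(R)$.

**(c)** (Theorem 4.3 in [IPP]; for the version without the homogeneity assumption made there, see Section 5 in [PV2]) If $X=X_1*_{X_0}X_2$ is a tracial amalgamated free product and $L\subset rXr$ is a property (T) II$_1$ factor, then $L\prec X_1$ or $L\prec X_2$. Separability of $X$ is not needed, since $L$ is separable and so lies in a separable sub-amalgam.

**(d)** ([CJ], [P1], [P2]) Let $L\subset rXr$ be a property (T) II$_1$ factor, with $X$ tracial. Trace preserving unital completely positive maps that tend pointwise to $\mathrm{id}_X$ do so uniformly in $\|\cdot\|_2$ on the unit ball of $L$. We use two standard consequences:

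- If $X$ is generated by an increasing net of subalgebras $X_n$, then $L\prec X_n$ for some $n$.
- If $X=X_1\otimes X_2$ and $X_2$ has the Haagerup property, then $L\prec X_1$.

**(e)** (Corollary 1.2 in [P3]) Let $\Lambda$ be a product of two countable non-amenable groups. Every cocycle for a Bernoulli action of $\Lambda$, with values in the unitary group of a separable tracial algebra, is cohomologous to a homomorphism.

**1.2. Discrete cores** (see [C1], [T]). Call a pair $(X,\omega)$, with $\omega$ a faithful normal state, *periodic* if $\sigma^\omega_{2\pi}=\mathrm{id}$. Put $\mathbb T=\mathbb R/2\pi\mathbb Z$. The algebra $\widetilde X=X\rtimes_{\sigma^\omega}\mathbb T$ is generated by $X$ and unitaries $h^{it}$, $t\in\mathbb T$.

The dual automorphism $\theta$ has fixed point algebra $X$ and satisfies $\theta(h^{it})=e^{-it}h^{it}$. The dual weight $\omega\circ\sum_n\theta^n$ equals $\operatorname{Tr}(h\,\cdot)$, for a semifinite trace with $\operatorname{Tr}\circ\,\theta=e^{-1}\operatorname{Tr}$.

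An *embedding* of periodic pairs is a unital normal embedding that preserves the states and intertwines the modular groups. It extends to the cores, with a $\theta$-equivariant trace preserving expectation onto the range.

Let $\omega_2$ be the state on $\mathbb M_2$ with density proportional to $\operatorname{diag}(1,e^{-1})$, and let $R_0=(\mathbb M_2,\omega_2)^{\otimes\mathbb N}$ be the Powers factor. Then $\widetilde R_0$ is the hyperfinite II$_\infty$ factor.

**1.3. Lemma.** *Every σ-finite von Neumann algebra $Q$ is contained, with a faithful normal expectation, in an algebra $X$ such that $(X,\omega)$ is periodic for some $\omega$ and is generated by the ranges of embeddings $(\mathbb M_2,\omega_2)\to(X,\omega)$. Moreover, $\operatorname{dens}X_*\leq\max(\aleph_0,\operatorname{dens}Q_*)$.*

*Proof.* The first step is standard. Take a faithful normal state $\rho$ on $Q$ and extend it canonically to $Q_1=Q\rtimes_{\sigma^\rho_{2\pi}}\mathbb Z$. The implementing unitary $u$ lies in the centralizer, and $\sigma_{2\pi}^\rho=\operatorname{Ad}(u)$ on $Q_1$. Write $u=k^{2\pi i}$, with $k\in\{u\}''$ positive and invertible. The normalization of $\rho(k^{-1}\cdot)$ is then periodic.

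Put $Y=Q_1\otimes R_0$ and $X=Y\otimes R_0$, with the product states. Let $X'\subset X$ be generated by all embedded copies of $(\mathbb M_2,\omega_2)$. It contains both copies of $R_0$ and is normalized by the unitaries of the centralizer of $X$.

Let $p$ be a projection in the centralizer of $Y$, and use the first tensor factor $\mathbb M_2$ of $R_0$. Conjugating $1\otimes e_{12}$ by $p\otimes\operatorname{diag}(1,-1)+(1-p)\otimes1$ gives $(1-2p)\otimes e_{12}$. Hence $p\otimes 1\in X'$, so $X'$ contains the centralizer of $Y$.

Now let $a\in Q_1$ be an eigenoperator of the modular group, and take $0\ne b\in R_0$ with the same eigenvalue. Then $a\otimes b^*$ is in the centralizer of $Y$. Multiplying it on both sides by the factor $1\otimes R_0\subset Y$, we get $a\in X'$. The eigenoperators generate $Q_1$, so $X'=X$. $\square$

## 2. Construction of the amalgam.

From now on $Q$ and $G$ are fixed, and $(X,\omega)$ is given by 1.3.

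**2.1. The algebras $B\subset B_1$ and $W$.** Fix a countable amenable ICC group $\Gamma$, with canonical unitaries $z_\gamma\in L(\Gamma)$. For a periodic pair $Y$, let $\Gamma$ act on $Y^{\otimes\Gamma}$ by Bernoulli shifts and put
$$\mathcal W(Y)=\big((Y^{\otimes\Gamma}\rtimes\Gamma)\otimes R_0\big)^{\sim}\otimes R .$$
Set
$$B=\mathcal W(\mathbb C)=L(\Gamma)\otimes\widetilde R_0\otimes R,\qquad B_1=\mathcal W(\mathbb M_2),\qquad W=\mathcal W(X).$$
Multiplication identifies
$$L^2(\mathcal W(Y))\ominus L^2(B)\simeq\big(L^2(Y^{\otimes\Gamma})\ominus\mathbb C\big)\otimes L^2(B).\tag{2.1.1}$$
Here $B$ acts on the right through the second leg. On the left, $z_\gamma$ acts as $\pi_\gamma\otimes z_\gamma$, where the shifts $\pi_\gamma$ tend weakly to $0$ as $\gamma\to\infty$.

In particular $L(\Gamma)'\cap\mathcal W(Y)\subset B$, so $\mathcal W(Y)$ is a II$_\infty$ factor. As $B_1$ is injective, ([C2]) and 1.1(b) allow us to view $B_1$ as a subfactor of $P$ in such a way that
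$$L^2(P)\ominus L^2(B_1)\ \text{ is a multiple of the coarse $B_1$-bimodule.}\tag{2.1.2}$$

Choose a continuous action $\beta^0$ of $\mathbb R^2$ on $R$ with $\beta^0_c$ outer for all $c\neq0$ ([Bl]). The group $K=\mathbb Z\times\mathbb R^2$ acts on $B_1$ by $\beta_{(n,c)}=\theta^n\otimes\beta^0_c$. This action preserves $B$. For $(n,c)\ne0$ its restriction to $B$ is outer: it scales the trace if $n\neq0$, and equals $\mathrm{id}\otimes\beta_c^0$ if $n=0$.

**2.2. The abelian algebra $A$.** By Lemma A.1 there are an abelian von Neumann algebra $(C,\tau)$, with $|C|\leq2^{\aleph_0}$, and an ergodic $\tau$-preserving automorphism $\delta$ such that
$$\text{every unitary of $C$ has the form $c^*\delta(c)$, with $c\in\mathcal U(C)$.}\tag{2.2.1}$$

Let $S$ be a well ordered set of cardinality $\mathfrak m$, disjoint from $G$, with least element $0$. Allowing repetitions, use $S$ to index:

- all elements $g_s$ of $G$;
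- all projections $p_s$ of $C$;
- a family of embeddings $(\mathbb M_2,\omega_2)\to(X,\omega)$ whose ranges generate $X$.

These embeddings induce $\theta$-equivariant maps $\varepsilon_s:B_1\to W$. Each $\varepsilon_s$ is the identity on $B$, and the ranges of the $\varepsilon_s$ generate $W$.

Let $\Lambda=(A_5*A_5)\times(A_5*A_5)$, with $A_5$ the alternating group. It is perfect, has the Haagerup property and satisfies 1.1(e). Let $\Omega=[0,1]^\Lambda$, with the Bernoulli action of $\Lambda$, and put
$$A=C\otimes L^\infty(\Omega^{G\sqcup S}).$$
Denote the $\Omega$-valued coordinates by $y_a$, $a\in G\sqcup S$. There are three commuting actions on $A$:

- $\delta$ acts on $C$ only;
- $\Lambda$ fixes $C$ and acts diagonally on the coordinates;
- $G$ acts by automorphisms $\Theta_g$ that fix $C$ and the $y_s$, $s\in S$, and send $y_{g'}$ to $y_{gg'}$.

We have $A^\Lambda=C$, so $\delta$ and $\Lambda$ together act ergodically.

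A *random variable* on a projection $e\in A$ will mean a measurable map, defined modulo null sets, from a model of a separable subalgebra of $Ae$ to a standard Borel space. Isomorphisms $\varphi:Ae\to Ae'$ act on random variables. A $K$-valued random variable $\kappa$ on $e$ defines, fiberwise, an automorphism $\beta_\kappa$ of $B_1\otimes Ae$, and
$$(\mathrm{id}\otimes\varphi)\beta_\kappa=\beta_{\varphi(\kappa)}(\mathrm{id}\otimes\varphi).$$

Put $D=B\otimes A$. Outerness, applied fiberwise over a separable subalgebra of $A$, gives:

(2.2.2) *If $x\in De$ has central support $e$ and $x\beta_{\kappa_1}(d)=\beta_{\kappa_2}(d)x$ for all $d\in De$, then $\kappa_1=\kappa_2$ and $x\in A$.*

**2.3. The labels.** Let $\Pi=\{(t,t^2):t\in\mathbb R\}\subset\mathbb R^2$. A direct computation shows:

(2.3.1) *If $a\ne b$ lie in $\Pi$ and $a+c,\ b+c\in\Pi$, then $c=0$.*

Fix a Borel injection $f:\Omega^5\times\{0,1\}\to\Pi$. Let $I$ be the set of all $i=(n,g,s,s')\in\mathbb Z\times G\times S\times S$ with $s\leq s'$. The *label* of $i$ is the $K$-valued random variable
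$$k_i=\Big(n,\ f\big(y_0,\ y_g,\ y_{gg_s},\ y_s,\ y_{s'},\ \delta^n(p_s)\big)\Big).\tag{2.3.2}$$
Different coordinates $y_a$ are almost everywhere different. Hence $k_i\neq k_j$ almost everywhere when $i\ne j$.

Write $i+1=(n+1,g,s,s')$ and $g'i=(n,g'g,s,s')$. Then
$$k_{i+1}=\delta(k_i)+(1,0),\qquad k_{g'i}=\Theta_{g'}(k_i).\tag{2.3.3}$$

**2.4. The algebra $N$.** Put
$$V=W\otimes(A\rtimes\Lambda),\qquad V_0=B\otimes(A\rtimes\Lambda)=D\rtimes\Lambda,$$
with canonical unitaries $u_\lambda$. For $i=(n,g,s,s')$, let $D_i=\varepsilon_s(B_1)\otimes A$. This is an amenable algebra with $D\subset D_i\subset V$.

Let $P_i$ be a copy of $P\otimes A$, and identify its subalgebra $B_1\otimes A$ with $D_i$ through $(\varepsilon_s\otimes\mathrm{id})\circ\beta_{k_i}$. Scale the trace of $P_i$ so that the identification is trace preserving. Using the trace preserving expectations, define
$$N=\mathop{*}_{V,\ i\in I}\ \big(V*_{D_i}P_i\big).$$
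This is a σ-finite algebra with a semifinite trace $\operatorname{Tr}$. We call the $P_i$ its *leaves*, and denote by $\iota_i:P\otimes A\to P_i\subset N$ the canonical isomorphisms. Thus $\iota_i$ is the identity on $A$, and $\iota_i|_D=\beta_{k_i}$.

The $D_i$ generate $W\otimes A$, so $N$ is generated by the leaves and the $u_\lambda$. For a finite set $F\subset I$, let $N_F$ be generated by $V$ and the $P_i$, $i\in F$.

Let $\theta$ act on $V$ by the dual automorphism on $W$, by $\delta$ on $A$, and trivially on the $u_\lambda$. Extend $\Theta_g$ to $V$ by fixing $W$ and the $u_\lambda$. By (2.3.3), these automorphisms extend to $N$, with
$$\theta\circ\iota_i=\iota_{i+1}\circ(\mathrm{id}\otimes\delta),\qquad \Theta_g\circ\iota_i=\iota_{gi}\circ(\mathrm{id}\otimes\Theta_g).$$
Then $\Theta$ is an action of $G$ commuting with $\theta$, and $\operatorname{Tr}\circ\,\theta=e^{-1}\operatorname{Tr}$.

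## 3. Controlling intertwiners.

The first lemma is a variant, for amenable cores, of the control of intertwiners in Section 1 of ([IPP]).

**3.1. Lemma.** *Let $(N_1,N_2)$ be either $(N_F,N_F)$ or $(P_i,P_j)$. Let $L$ be a non-amenable* II$_1$ *factor and $\pi_k:L\to N_k$, $k=1,2$, normal $*$-homomorphisms, with $\operatorname{Tr}(\pi_1(1))<\infty$. Suppose that $x\in\pi_1(1)N\pi_2(1)$ satisfies $\pi_1(a)x=x\pi_2(a)$ for all $a\in L$. Then $x\in N_1$ if $N_1=N_2$, and $x=0$ otherwise.*

*Proof.* Let $\mathcal H=L^2(N)\ominus L^2(N_1)$ if $N_1=N_2$, and $\mathcal H=L^2(N)$ otherwise. The algebra $N$ is the free product over $N_F$ of the algebras $N_F*_{D_l}P_l$, $l\notin F$. It is also the free product over $D_i$ of $P_i$ and the algebra generated by $V$ and the other leaves.

In each case, decomposing into reduced words shows that the $N_1$-$N_2$ bimodule $\mathcal H$ is a direct sum of bimodules of the form $L^2(N_1)\otimes_{D_l}\mathcal K$. The $D_l$ are amenable, so $\mathcal H$ is weakly contained in the coarse bimodule. The same then holds for the $L$-bimodule $\pi_1(1)\mathcal H\pi_2(1)$.

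Since $L$ is a non-amenable factor, this $L$-bimodule has no non-zero central vector ([C2]). But the component of $x$ in $\mathcal H$ is a central vector. $\square$

**3.2. Lemma.** *Let $x\in N$. Suppose that for each $b\in B$ there is $d\in D$ with $\|d\|\leq\|b\|$ and $bx=xd$. Then $x\in V_0$.*

*Proof.* We claim that $L^2(N)\ominus L^2(V_0)$ is a direct sum of spaces $\mathcal H_1\otimes\mathcal H_2$ with two properties: $D$ acts on the right through $\mathcal H_2$, and $z_\gamma$ acts on the left as a tensor product of unitaries $a_\gamma\otimes a'_\gamma$, with $a_\gamma\to0$ weakly as $\gamma\to\infty$.

For $L^2(V)\ominus L^2(V_0)$ this follows from (2.1.1). By (2.1.2), the $D_i$-bimodule $L^2(P_i)\ominus L^2(D_i)$ is a multiple of $L^2(D_i)\otimes_AL^2(D_i)$. Cut each reduced word at its first letter from a leaf. This writes $L^2(N)\ominus L^2(V)$ as a direct sum of bimodules
$$L^2(V)\otimes_A\mathcal K=L^2(W)\otimes\big(L^2(A\rtimes\Lambda)\otimes_A\mathcal K\big),$$
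on which $z_\gamma$ acts through the first leg. This proves the claim.

Choose contractions $d_\gamma\in D$ with $z_\gamma x=xd_\gamma$. For a finite projection $p\in\widetilde R_0$, put $\xi=p(x-E_{V_0}(x))$. As $p$ commutes with $z_\gamma$, we have $z_\gamma\xi=\xi d_\gamma$. By the claim,
$$\|\xi\|_2^2=\langle z_\gamma\xi,\xi d_\gamma\rangle\longrightarrow0 .$$
So $\xi=0$, and we let $p\nearrow1$. $\square$

**3.3. Corollary.** *We have $D'\cap N=A$ and $\mathcal Z(N)=C$. If $u\in\mathcal U(N)$ normalizes $D$ and commutes with all bounded Borel functions of $y_0$, then $u\in D$.*

*Proof.* By 3.2, all the elements in question lie in $D\rtimes\Lambda$. The action of $\Lambda$ on $\Omega$ is essentially free, so the commutant in $D\rtimes\Lambda$ of the functions of $y_0$ is $D$. Finally, $\mathcal Z(D)=A$ and $A^\Lambda=C$. $\square$

## 4. Rigid subalgebras: leaves are sent to leaves.

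Fix a non-zero finite projection $p\in B$. Since $Q$ is arbitrary, the central algebra $V$ may well contain copies of $P$. They can be told apart from the leaves by their relative commutants.

**4.1. Proposition.** *Let $r\leq p$ be a projection and $L\subset rNr$ a property* (T) II$_1$ *factor with $L'\cap rNr$ abelian. Then there exist $j\in I$, non-zero projections $q\in L$, $e\in L'\cap rNr$ and a partial isometry $w\in pNp$ such that $ww^*=qe$ and $w^*Lw\subset P_j$.*

*Proof.* Say that $L$ *can be moved into* a subalgebra $N'$ if there are $q,e,w$ as in the statement with $w^*Lw\subset N'$. In that case $w^*Lw$ is again a property (T) factor with abelian relative commutant. Successive moves compose.

Let $N'$ be a leaf or one of the $N_F$, and suppose that $L\prec pN'p$, as witnessed by $q,\pi,w$. Then $w^*w$ commutes with $\pi(qLq)$, so it lies in $N'$ by 3.1. Thus $w^*Lw=\pi(qLq)w^*w\subset N'$. Also, $ww^*$ lies in $(qLq)'\cap qNq=q(L'\cap rNr)$. So $L$ can be moved into $N'$.

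By 1.1(d), we can therefore move $L$ into some $N_F$. For $j\in F$ we have
$$pN_Fp=pN_{F\setminus\{j\}}p*_{pD_jp}pP_jp,$$
because $p$ is part of a system of matrix units of $B\subset D_j$. By 1.1(c) and induction on $|F|$, we can move $L$ into a leaf or into $V$.

It remains to exclude that $L\subset pVp=pWp\otimes(A\rtimes\Lambda)$. Being separable, $L$ would lie in $pWp\otimes V'$, where $V'\simeq C'\otimes L(\mathbb Z\wr\Lambda)$ with $C'\subset C$ separable. The algebra $V'$ has the Haagerup property ([CSV]). By 1.1(d) we get $L\prec pWp$, say through $q,\pi,w$.

The relative commutant of $\pi(qLq)$ in $\pi(q)V\pi(q)$ has $A\rtimes\Lambda$ as a tensor factor, so it is of type II$_1$. Its corner by $w^*w$ is carried by $\operatorname{Ad}(w)$ into the abelian algebra $q(L'\cap rNr)$. This is a contradiction. $\square$

**4.2. Definition.** Let $\alpha\in\operatorname{Aut}(N)$. A *chart* for $\alpha$ from $i$ to $j$ consists of non-zero projections $e,e'\in A$, an isomorphism $\varphi:Ae\to Ae'$ and a partial isometry $v\in N$, such that $vv^*=\alpha(e)$, $v^*v=e'$ and
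$$\alpha(\iota_i(x))\,v=v\,\iota_j\big((\mathrm{id}\otimes\varphi)(x)\big),\qquad x\in P\otimes Ae .$$
We call $e$ the *domain* and $e'$ the *range* of the chart.

A chart restricts to any non-zero projection of $Ae$. Its inverse, given by $\varphi^{-1}$ and $\alpha^{-1}(v^*)$, is a chart for $\alpha^{-1}$ from $j$ to $i$. Taking $x\in B\otimes Ae$, we get
$$\alpha(d)\,v=v\,(\mathrm{id}\otimes\varphi)\beta_\kappa(d)\quad(d\in De),\qquad\text{where }\kappa=\varphi^{-1}(k_j)-k_i.\tag{4.2.1}$$

**4.3. Theorem.** *Let $\alpha\in\operatorname{Aut}(N)$ and $i\in I$. Every non-zero projection $e\in A$ dominates the domain of a chart for $\alpha$ starting from $i$.*

*Proof.* We allow ourselves to shrink $e$ during the proof.

*Step 1: there are $j\in I$ and $v\in N$ with $vv^*=\alpha(e)$, $v^*v=e'\in A$ and $v^*\alpha(P_ie)v\subset P_je'$.*

Let $q\in P$ be a non-zero finite projection. After shrinking $q$ and cutting $e$ by a central projection of $N$, we may assume that $\alpha(\iota_i(q)e)$ is subequivalent to $p$. By 3.1, the relative commutant of the property (T) factor $\iota_i(qPq)e$ is $\iota_i(q)Ae$, which is abelian.

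Apply 4.1 and shrink $q$ and $e$ again. We get a partial isometry $w$ with $ww^*=\alpha(\iota_i(q)e)$ and $w^*\alpha(\iota_i(qPq))w\subset P_j$. By 3.1, $P_j$ also contains the relative commutant of this factor. Hence $w^*\alpha(P_i)w\subset P_j$.

Let $e'\in A$ be the central support of $w^*w$ in $P_j$. The algebras $P_ie$ and $P_je'$ are σ-finite and properly infinite. So they have countably infinite systems of matrix units $(a_{kl})$ and $(b_{kl})$, with diagonals summing to $e$ and $e'$, such that $a_{11}=\iota_i(q)e$ and $b_{11}=w^*w$. Take
$$v=\sum_k\alpha(a_{k1})\,w\,b_{1k}.$$

*Step 2: we may assume that $v^*\alpha(P_ie)v=P_je'$.*

Apply Step 1 to $\alpha^{-1}$, $j$ and $e'$. We get $l\in I$, a non-zero $e_1'\leq e'$ and a partial isometry $v_1$ with
$$v_1v_1^*=\alpha^{-1}(e_1'),\qquad v_1^*\alpha^{-1}(P_je_1')v_1\subset P_l.$$
The projection $ve_1'v^*$ commutes with $\alpha(P_i)$, so it lies in $\alpha(A)$ by 3.3. After shrinking $e$ we may thus assume that $e_1'=e'$.

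The partial isometry $x=\alpha^{-1}(v)v_1$ satisfies $xx^*=e$, $x^*x=v_1^*v_1$ and
$$x^*P_ix\ \subset\ v_1^*\alpha^{-1}(P_je')v_1\ \subset\ x^*x\,P_l\,x^*x.\tag{4.3.1}$$
So $x$ intertwines $\iota_i|_P$ with a homomorphism of $P$ into $P_l$. Apply 3.1 to the elements $\iota_i(q)x$, for finite projections $q\nearrow1$. We get $l=i$ and $x\in P_i$. The two ends of (4.3.1) then coincide, so its first inclusion is an equality. This proves Step 2.

*Step 3: adjusting $v$.* Through $\iota_i$ and $\iota_j$, the map $\operatorname{Ad}(v^*)\circ\alpha$ becomes an isomorphism $P\otimes Ae\to P\otimes Ae'$. Let $\varphi$ be its restriction to the centers. Composing with $\mathrm{id}\otimes\varphi^{-1}$ gives an automorphism $\eta$ of $P\otimes Ae$ that fixes the center.

Take a separable subalgebra $A'\subset Ae$ with $\eta^{\pm1}(P)\subset P\otimes A'$. On $P\otimes A'$, the map $\eta$ is a measurable field of automorphisms of $P$, all of them inner by 1.1(a). By measurable selection, $\eta$ is inner on $P\otimes A'$, and the same unitary implements it on $P\otimes Ae$. Multiplying $v$ on the right by a suitable unitary of $P_je'$ now yields a chart. $\square$

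**4.4. Proposition.** *Let $\alpha\in\operatorname{Aut}(N)$.*

*1°. In every chart for $\alpha$, the variable $\kappa$ takes values in $\mathbb Z\times\{0\}$, and $\varphi(y_0)=y_0$ on the range.*

*2°. Two charts for $\alpha$ with the same domain, between any leaves, satisfy $\varphi_1=\varphi_2$, $\kappa_1=\kappa_2$ and $v_2^*v_1\in A$.*

*Proof.* Consider two charts with domain $e$ and ranges $e_1',e_2'$. Put $\Psi_k=(\mathrm{id}\otimes\varphi_k)\beta_{\kappa_k}$ and $x=v_2^*v_1$. By (4.2.1),
$$x^*x=e_1',\qquad xx^*=e_2',\qquad x\Psi_1(d)=\Psi_2(d)x\quad(d\in De).$$
By 3.2, $x=\sum_\lambda x_\lambda u_\lambda$ with $x_\lambda\in D$. Comparing Fourier coefficients gives
$$x_\lambda\,\lambda(\Psi_1(d))=\Psi_2(d)\,x_\lambda\qquad(d\in De).$$

Let $f_\lambda\in A$ be the central support of $x_\lambda$. Then $f_\lambda\leq e_2'\lambda(e_1')$ and $\bigvee_\lambda f_\lambda=e_2'$. For $d\in Ae$ the last identity reads $\lambda(\varphi_1(d))f_\lambda=\varphi_2(d)f_\lambda$. Hence
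$$\varphi_2=\lambda\circ\varphi_1\quad\text{on }Ae_\lambda,\qquad\text{where }e_\lambda=\varphi_2^{-1}(f_\lambda).\tag{4.4.1}$$
Now (2.2.2) gives $\kappa_1=\kappa_2$ on $e_\lambda$, and $x_\lambda\in A$. Since $\bigvee_\lambda e_\lambda=e$, we have $\kappa_1=\kappa_2$.

To prove 1°, take a chart from $i$ to $j$ with domain $e$, and let $c$ be the $\mathbb R^2$-component of its $\kappa$. Choose $i'\ne i$ with the same first entry as $i$. The $\Pi$-components $a$ of $k_i$ and $b$ of $k_{i'}$ are almost everywhere different.

By 4.3, $e$ is a sum of domains of charts starting from $i'$. We have just seen that these charts have the same $\kappa$. So (4.2.1) shows that both $a+c$ and $b+c$ take values in $\Pi$ on $e$. By (2.3.1), $c=0$. Thus $\varphi$ maps the $\Pi$-component of $k_i$ to that of $k_j$. As $f$ is injective, $\varphi(y_0)=y_0$ on the range.

Finally, 1° and (4.4.1) give $\lambda(y_0)=y_0$ on $f_\lambda$. By freeness, $f_\lambda=0$ for $\lambda\neq1$. Therefore $\varphi_1=\varphi_2$ and $x=x_1\in A$. $\square$

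## 5. Automorphisms commuting with the scaling.

**5.1. Proposition.** *Every automorphism of $N$ has an inner perturbation $\alpha$ with the following properties.*

*(a) $\alpha|_D=(\mathrm{id}\otimes\varphi)\beta_\kappa$, where $\varphi\in\operatorname{Aut}(A)$ fixes $y_0$ and $\kappa$ takes values in $\mathbb Z\times\{0\}$.*

*(b) For each $i\in I$, there is a partition of $1$ into projections $e\in A$, each of which admits some $j\in I$ with*
$$\alpha\circ\iota_i=\iota_j\circ(\mathrm{id}\otimes\varphi)\quad\text{on }P\otimes Ae.$$

*Proof.* Let $\alpha_0\in\operatorname{Aut}(N)$. By 4.3, there are charts $(e_n,e_n',\varphi_n,v_n)$ for $\alpha_0$ with $\sum_ne_n=1$.

The ranges are mutually orthogonal. Indeed, suppose that $z=e_n'e_m'\neq0$ with $n\ne m$. By 4.4.2° for $\alpha_0^{-1}$, we get $\varphi_n^{-1}(z)=\varphi_m^{-1}(z)\leq e_ne_m=0$, which is absurd.

The ranges also sum to $1$. Otherwise, 4.3 for $\alpha_0^{-1}$ gives a chart for $\alpha_0$ whose range is orthogonal to all the $e_n'$. Its domain meets some $e_n$, and this contradicts 4.4.2°.

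So $v=\sum_nv_n$ is unitary and $\varphi=\bigoplus_n\varphi_n$ is an automorphism of $A$. Put $\alpha=\operatorname{Ad}(v^*)\circ\alpha_0$. Then (a) follows from (4.2.1) and 4.4.1°.

Consider any other chart for $\alpha_0$, with partial isometry $v'$. By 4.4.2°, its isomorphism is a restriction of $\varphi$, and $v^*v'\in A$. Since $A$ is central in every leaf, (b) follows from 4.3. $\square$

**5.2. Theorem.** *Every automorphism of $N$ that commutes with $\theta$ has the form $\operatorname{Ad}(u)\circ\theta^m\circ\Theta_g$, with $u\in\mathcal U(N)$, $m\in\mathbb Z$ and $g\in G$.*

*Proof.* Pass to an inner perturbation $\alpha$ as in 5.1. It commutes with $\theta$ modulo inner automorphisms.

*Step 1: $\kappa$ is constant.* Let $\rho$ be $\theta$ or one of the $\operatorname{Ad}(u_\lambda)$. The automorphism $\rho\alpha\rho^{-1}\alpha^{-1}$ is inner, preserves $D$ and fixes the functions of $y_0$. By 3.3, it is implemented by a unitary of $D$. On the other hand,
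$$\rho\alpha\rho^{-1}|_D=(\mathrm{id}\otimes\rho\varphi\rho^{-1})\,\beta_{\rho(\kappa)}.$$
Restricting to $A$ shows that $\varphi$ commutes with $\rho|_A$. Then (2.2.2) gives $\rho(\kappa)=\kappa$. By ergodicity, $\kappa=(m,0)$ is constant.

Replace $\alpha$ by $\theta^{-m}\alpha$. Properties (a) and (b) persist, now with $\kappa=0$, and $\varphi$ still commutes with $\delta$ and $\Lambda$. Restricting the identity in (b) to $B\otimes Ae$, we obtain
$$\varphi(k_i)=k_j\quad\text{on }\varphi(e),\qquad\text{for }i,e,j\text{ as in (b)}.\tag{5.2.1}$$

*Step 2: $\varphi$ comes from $G$.* Each $y_a$ occurs as an argument in some label (2.3.2). By (5.2.1), the projections $\{\varphi(y_a)=y_{a'}\}$ have supremum $1$, where $a'$ runs over $G$ if $a\in G$, and over $S$ if $a\in S$. Each of these projections is invariant under $\delta$ and $\Lambda$. Hence
$$\varphi(y_a)=y_{\pi(a)}$$
for a map $\pi$ with $\pi(G)\subset G$ and $\pi(S)\subset S$.

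The map $\pi$ is injective because $\varphi$ is. We also have $\varphi(C)=C$, since $C=A^\Lambda$. A coordinate outside the range of $\pi$ would thus be independent of $\varphi(A)=A$. So $\pi$ is bijective.

Apply (5.2.1) to $i=(0,g',s,s')$. The only possible $j$ is $(0,\pi(g'),\pi(s),\pi(s'))$, and we read off
$$\pi(s)\leq\pi(s'),\qquad\pi(g'g_s)=\pi(g')\,g_{\pi(s)},\qquad\varphi(p_s)=p_{\pi(s)}.$$
An increasing bijection of a well ordered set is the identity, so $\pi(s)=s$ for all $s\in S$. It follows that $\varphi$ is the identity on $C$, and that $\pi|_G$ is left translation by $g=\pi(1)$. Thus $\varphi=\Theta_g|_A$.

*Step 3: what remains is inner.* Replace $\alpha$ by $\Theta_g^{-1}\alpha$, so that $\varphi=\mathrm{id}$. Distinct labels are almost everywhere different, so (5.2.1) forces $j=i$. Hence $\alpha$ is the identity on every leaf.

The elements $c_\lambda=\alpha(u_\lambda)u_\lambda^*$ then lie in $D'\cap N=A$ and form a 1-cocycle for $\Lambda$. They all belong to $C'\otimes L^\infty(\Omega^J)$, for some separable $C'\subset C$ and some countable $J\subset G\sqcup S$. So we may view them as a $\mathcal U(C')$-valued cocycle for the Bernoulli action of $\Lambda$ on $\Omega^J$.

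Since $\Lambda$ is perfect, 1.1(e) gives $a\in\mathcal U(A)$ with $c_\lambda=a\lambda(a^*)$. Now $\alpha$ and $\operatorname{Ad}(a)$ agree on the leaves and on the $u_\lambda$, hence on $N$. $\square$

## 6. Passing to fixed points: factors with prescribed $\operatorname{Out}(M)$.

Put $M=N^\theta$. It is σ-finite and invariant under $\Theta$.

The unitaries $h^{it}\in B$ satisfy $\theta(h^{it})=e^{-it}h^{it}$. By Landstad duality ([T], Chapter X), $N=M\rtimes_\sigma\mathbb T$, where $\sigma_t=\operatorname{Ad}(h^{it})|_M$ and $\theta$ is the dual automorphism.

The trace preserving expectation $E:N\to W$ commutes with $\theta$. It therefore restricts to a faithful normal expectation of $M$ onto
$$W^\theta=(X^{\otimes\Gamma}\rtimes\Gamma)\otimes R_0\otimes R .$$
Composing it with the canonical state of $W^\theta$ gives a faithful normal state $\psi$ on $M$, whose dual weight is $\operatorname{Tr}(h\,\cdot)$. Hence $\sigma=\sigma^\psi$.

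**6.1. Lemma.** *$M$ is a factor of type* III$_0$.

*Proof.* A central element of $M$ is fixed by $\sigma^\psi$. So it lies in $\mathcal Z(N)^\theta=C^\delta=\mathbb C$.

Suppose that $M$ is semifinite. Then $\sigma_t=\operatorname{Ad}(a_t)$ for a continuous one-parameter unitary group $(a_t)$ in $M$. The unitaries $c_t=a_t^*h^{it}$ commute with $M$ and with all the $h^{is}$, so they lie in $C$. They satisfy $\delta(c_t)=e^{-it}c_t$, whence $\tau(c_t)=0$ for $0<t<2\pi$. This contradicts continuity at $t=0$. So $M$ is of type III.

Given $t\in\mathbb R$, (2.2.1) provides $c\in\mathcal U(C)$ with $\delta(c)=e^{it}c$. Then $ch^{it}$ lies in $M$ and implements $\sigma_t$. So all modular automorphisms are inner, which excludes the types III$_\mu$, $0<\mu\leq1$ ([C1]). $\square$

**6.2. Lemma.** *Every $\alpha\in\operatorname{Aut}(M)$ extends to an automorphism of $N$ that commutes with $\theta$.*

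*Proof.* Let $w_t=(D(\psi\circ\alpha^{-1}):D\psi)_t$ be the Connes cocycle, so that $\alpha\sigma_t\alpha^{-1}=\operatorname{Ad}(w_t)\sigma_t$. The unitary $w_{2\pi}$ is central, hence scalar. After multiplication by a character of $\mathbb R$, the cocycle $w$ is therefore $2\pi$-periodic.

The formulas $x\mapsto\alpha(x)$ for $x\in M$ and $h^{it}\mapsto w_th^{it}$ now define an automorphism of $M\rtimes_\sigma\mathbb T$. It commutes with the dual automorphism. $\square$

*Proof of Theorem 0.2.* Each of the inclusions $Q\subset X\subset W^\theta\subset M$ has a faithful normal expectation. This gives 1°. The algebra $N$ is generated by $\mathfrak m$ elements, which gives 3°.

Let $\alpha\in\operatorname{Aut}(M)$. By 6.2 and 5.2, it is the restriction of an automorphism $\operatorname{Ad}(u)\theta^m\Theta_g$ of $N$ that commutes with $\theta$. Then $\operatorname{Ad}(u)$ commutes with $\theta$, so $u^*\theta(u)\in\mathcal Z(N)=C$. By (2.2.1), we can write $u^*\theta(u)=c^*\delta(c)$ with $c\in\mathcal U(C)$. The unitary $uc^*$ is fixed by $\theta$, and
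$$\alpha=\operatorname{Ad}(uc^*)\circ\Theta_g|_M .$$

For uniqueness, suppose that $\Theta_g|_M=\operatorname{Ad}(u)$ with $u\in\mathcal U(M)$. The automorphism $\operatorname{Ad}(u^*)\Theta_g$ of $N$ fixes $M$ pointwise and sends $h^{it}$ to $u^*\sigma_t(u)h^{it}$. These two unitaries therefore implement the same automorphism of $M$, so $u^*\sigma_t(u)$ is scalar. As a function of $t$ it is a character of $\mathbb T$.

Thus $\operatorname{Ad}(u)=\Theta_g\theta^{-m}$ on $N$, for some $m\in\mathbb Z$. By 3.3, $u\in D$. So $\Theta_g=\delta^m$ on $A$, and $\Theta_g$ fixes all the coordinates $y_a$. Hence $g=1$. $\square$

*Proof of Theorem 0.1.* Take $Q=\mathbb C$ and $G=\{1\}$ in 0.2. It only remains to bound the density character from below. By (2.2.1), every complex number of modulus one is an eigenvalue of $\delta$. So $L^2(C)$, and with it $L^2(N)\simeq L^2(M)\otimes L^2(\mathbb T)$, has dimension at least $2^{\aleph_0}$. $\square$

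The last argument extends the usual Baire category proof in the separable case (cf. [K]).

*Proof of Proposition 0.3.* Suppose that $\nu=\operatorname{dens}M_*<\operatorname{cov}(\mathcal M)$, and fix a faithful normal state $\psi$. With the $*$-strong topology, $\mathcal U(M)$ is a completely metrizable group of density at most $\nu$. So is the closed subgroup
$$\mathcal G=\{(t,u)\in\mathbb R\times\mathcal U(M):\sigma_t^\psi=\operatorname{Ad}(u)\}.$$
By hypothesis, the projection $\pi:\mathcal G\to\mathbb R$ is onto. Its kernel is the circle.

Let $U$ be a neighborhood of the identity in $\mathcal G$. Then $\nu$ translates of $\pi(U)$ cover $\mathbb R$, so $\pi(U)$ is somewhere dense. Hence the closure of $\pi(U^{-1}U)$ is a neighborhood of $0$. A continuous homomorphism from a completely metrizable group that has this property for every $U$ is open ([Pe]).

Thus $\mathcal G$ is a topological extension of $\mathbb R$ by the circle, hence a Lie group. It contains a one-parameter subgroup of the form $t\mapsto(t,u_t)$. The modular group is then implemented by a continuous unitary group in $M$, so $M$ is semifinite ([T], Chapter VIII). This is a contradiction. $\square$

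## Appendix: An ergodic automorphism with trivial 1-cohomology.

**A.1. Lemma.** *There exist an abelian von Neumann algebra $C$ with $|C|\leq2^{\aleph_0}$, a faithful normal state $\tau$ and an ergodic $\tau$-preserving automorphism $\delta$, such that every unitary of $C$ has the form $c^*\delta(c)$ with $c\in\mathcal U(C)$.*

*Proof.* We iterate the skew product construction. First let $(C,\tau,\delta)$ be any ergodic system with $|C|\leq2^{\aleph_0}$. We construct an ergodic extension, with the same bound on its cardinality, in which all unitaries of $C$ become coboundaries.

Let $\mathfrak A$ be the universal abelian C\*-algebra generated by $C$ and by unitaries $c_u$, $u\in\mathcal U(C)$. Extend $\delta$ to $\mathfrak A$ by $\delta(c_u)=uc_u$. The invariant states of $\mathfrak A$ that extend $\tau$ form a compact convex set. It is non-empty, as it contains the product of $\tau$ with Haar measure.

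This set is a face of the set of all invariant states. Indeed, an invariant state on $C$ that is dominated by a multiple of $\tau$ has an invariant density, and so equals $\tau$. An extreme point of the face is therefore an ergodic measure on the spectrum of $\mathfrak A$. Its $L^\infty$-algebra is the required extension. It has at most $(2^{\aleph_0})^{\aleph_0}=2^{\aleph_0}$ elements.

Starting from $C_0=\mathbb C$, define systems $C_\xi$ for the ordinals $\xi\leq\omega_1$. Use the above extension at successor stages and the tracial inductive limit at limit stages. Ergodicity passes to limits, because the expectations onto earlier stages commute with $\delta$. The bound on the cardinality passes to limits as well.

Put $C=C_{\omega_1}$. Each element of $C$ is a $\|\cdot\|_2$-limit of a sequence from earlier stages, so it lies in some $C_\xi$ with $\xi<\omega_1$. If it is unitary, it is a coboundary in $C_{\xi+1}$. $\square$
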